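\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\trans}{{\sf T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{Th}{Theorem}
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[Th]{Remark}
\allowdisplaybreaks

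\title[Bulk universality for mixture models]{Bulk universality for the Gram matrix of mixture models\\ and for Gaussian matrices without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a $p\times n$ matrix, with $p$ and $n$ of the same order, whose columns are independent centered Gaussian vectors split into $k$ classes with covariances $p^{-1}C_1,\ldots,p^{-1}C_k$. We prove that, at any energy in the bulk of all classes, the local eigenvalue statistics of $W^\trans W$ are those of the GOE, provided the graph with weights $p^{-1}\tr C_aC_b$ has spectral gap at least $n^{-1+\eps}$. The number of classes is arbitrary, the matrices $C_a$ are bounded with a well conditioned mean but need not commute or be invertible, and the exponent $-1$ is optimal. This is a special case of a theorem on real symmetric $N\times N$ Gaussian matrices whose entries have an arbitrary covariance of operator norm $O(1/N)$: their bulk statistics are universal unless the ensemble has an approximate symmetry at precision $N^{-1+\eps}$. No lower bound on the covariance, no decay of correlations and no algebraic structure is assumed. The main step is a quartic form of quantum unique ergodicity for the eigenvectors.
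\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
The object of this article is the Gram matrix $W^\trans W$ of $n$ independent vectors $w_1,\ldots,w_n\in\R^p$, each drawn from one of the laws $\mathcal N(0,p^{-1}C_a)$, $1\le a\le k$. This matrix governs the noise in kernel spectral clustering \cite{CB} and describes multi-user channels in wireless communications \cite{WCDS}. Benaych-Georges and Couillet \cite{BC} determined its spectrum at the macroscopic scale: the eigenvalues follow a deterministic measure $\mu$, given by a fixed-point system, and no nonzero eigenvalue lies far from the support of $\mu$.

We ask what the spectrum looks like at the scale $1/n$ of the individual eigenvalues. The Wigner--Dyson--Mehta prediction is the ${\rm Sine}_1$ process of the Gaussian Orthogonal Ensemble (GOE). It cannot always be right: two classes supported on orthogonal subspaces produce two independent spectra. We show that in the bulk this is the only obstruction, and that an overlap of order $n^{-1+\eps}$ between the classes removes it. The proof does not use the independence of the columns. It applies to any real symmetric Gaussian matrix of mean-field size, where the obstruction takes the form of an approximate symmetry of the ensemble.

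Let us place this among earlier results. For sample covariance matrices, bulk universality is classical when $k=1$ and $C_1=I$ (see \cite{PY} and its references). Local laws are known for one general covariance \cite{KY,FMPW,MM} and for variance profiles \cite{AEKgram}. For correlated matrices, the universality theorems of \cite{AEK,Che,EKS} allow non-Gaussian entries, but they require the covariance of the entries to be bounded \emph{below} by a multiple of that of the GOE, so that a GOE component can be split off. This fails as soon as one linear combination of the entries is deterministic, in particular for the linearization of $W^\trans W$. Universality without such a bound has been proved for structured models, notably band matrices with independent entries \cite{BEYY,YY,ER} and, very recently, polynomials in Wigner matrices \cite{Poly}. For Gaussian matrices with no structure, the intrinsic freeness theory of \cite{BBvH} locates the spectrum, at scales much larger than the spacing.

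Several of our tools come from these works. Following resolvents along characteristics is the method of \cite{vSW,CEH,EHR,YY}. Deducing ergodicity of eigenvectors from two-resolvent bounds for traceless observables goes back to \cite{CES}, and using ergodicity to prove universality goes back to \cite{BEYY}. We identify the limit through the loop equation criterion of Bourgade and Huang \cite{BH}, which is combined with an ergodicity estimate in \cite{Poly} as well. The new ingredients are Lemma~\ref{lem:stab}, which turns the absence of symmetry into stability of the Dyson equation, and the quartic estimate of Proposition~\ref{prop:que}.

\subsection{Model presentation}
Throughout, $K\ge1$ and $\eps\in(0,1]$ are fixed, and all other data, including $k$ and the energy $E$, may vary with the dimension. We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. Traces are not normalized, and ${\rm Sine}_1$ is taken with intensity $1/\pi$.

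\subsubsection*{The mixture}
Let $n=n_1+\cdots+n_k$, $c_0=p/n$ and $c_a=n_a/n$. The matrix $W=[w_1,\ldots,w_n]$ has independent columns, $n_a$ of which have law $\mathcal N(0,p^{-1}C_a)$. We write $a(i)$ for the class of $w_i$. By \cite{BC}, for $\Im z>0$ the system
\begin{equation}\label{eq:system}
c_0g_a=-\frac1{z\,(1+p^{-1}\tr C_a\tilde Q)},\qquad \tilde Q=-\frac1z\Big(I+\sum_{b=1}^kc_bg_bC_b\Big)^{-1}
\end{equation}
has a unique solution such that the $c_0g_a$ are Stieltjes transforms of probability measures on $\R_+$. The measure $\mu$ has Stieltjes transform $m_\mu=c_0\sum_ac_ag_a$. Define the \emph{overlaps} $t_{ab}=p^{-1}\tr C_aC_b$ and the \emph{overlap gap}
\[
\gamma_W=\min_{y\in\R^k\text{ non constant}}\ \frac{\sum_{a,b}c_ac_b\,t_{ab}\,(y_a-y_b)^2}{\sum_{a,b}c_ac_b\,(y_a-y_b)^2},
\]
with $\gamma_W=1$ if $k=1$.

\subsubsection*{The general model}
Any real symmetric $N\times N$ matrix with jointly Gaussian entries can be written $X=A_0+\sum_{r\ge1}\xi_rA_r$, with finitely many deterministic real symmetric $A_r$ and independent standard Gaussian $\xi_r$. Set $\cS(Y)=\sum_{r\ge1}A_rYA_r$. For $\Im z>0$, the Dyson equation
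\begin{equation}\label{eq:dyson}
M^{-1}=A_0-z-\cS(M)
\end{equation}
has a unique solution with $\Im M=(M-M^*)/2\ii>0$, see \cite{HRS}. Given $E\in\R$, we put $H=X-E$ and make three assumptions.
\begin{itemize}
\item[(A1)] \emph{Mean-field size.} We have $\|A_0\|\le K$, $|E|\le K$, and $\operatorname{Var}(\tr XY)\le KN^{-1}\|Y\|_2^2$ for all real matrices $Y$.
\item[(A2)] \emph{Bulk.} At $z=E$, \eqref{eq:dyson} has a solution $M=M^\trans$ with $\|M\|\le K$ and $\Gamma:=\Im M\ge K^{-1}I$.
\item[(A3)] \emph{No approximate symmetry.} With $\gamma=N^{-1+\eps}$, for all real matrices $Y_1,Y_2$,
\[
\E\|HY_2-Y_1H\|_2^2\ \ge\ \gamma\,\min_{y\in\R}\big(\|Y_1-yI\|_2^2+\|Y_2-yI\|_2^2\big).
\]
\end{itemize}

\subsection{Main results}

\begin{Th}\label{th:mix}
Suppose that $K^{-1}\le p/n\le K$, $\max_a\|C_a\|\le K$, $\sum_ac_aC_a\ge K^{-1}I$ and
\[
\gamma_W\ge n^{-1+\eps}.
\]
Let $E\in[K^{-1},K]$ be such that \eqref{eq:system} has a solution at $z=E$ with $|g_a|\le K$ and $\Im g_a\ge K^{-1}$ for all $a$. Then, for large $n$, $\mu$ has an analytic density $f$ near $E$, and
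\[
\sum_{i=1}^n\delta_{\pi nf(E)(\lambda_i(W^\trans W)-E)}\ \longrightarrow\ {\rm Sine}_1
\]
in distribution, for the vague topology, as $n\to\infty$. Moreover, there is a constant $c>0$ with the following property. For large $n$ and any deterministic real matrix $D$ with $\|D\|\le1$, with probability at least $1-n^{-c}$, all unit eigenvectors $v$ of $W^\trans W$ with eigenvalue within $n^{-1+c}$ of $E$ satisfy
\[
\Big|v^\trans Dv-\frac{\sum_iD_{ii}\Im g_{a(i)}}{\sum_i\Im g_{a(i)}}\Big|\le n^{-c}.
\]

If $K^{-1}\le p/n\le K$ and $K^{-1}I\le C_a\le KI$ for all $a$, these conclusions hold at every $E\in[K^{-1},K]$ such that $\limsup_{\eta\downarrow0}\Im m_\mu(E+\ii\eta)\ge K^{-1}$.
\end{Th}

\begin{rem}[The exponent $-1$ is optimal]\label{rem:sharp}
Take two classes of equal size, with $C_1=I_{p/2}\oplus\nu I_{p/2}$ and $C_2=\nu I_{p/2}\oplus I_{p/2}$. Then $\gamma_W=\nu$, $\mu$ is a Marchenko--Pastur law, and the other hypotheses of Theorem~\ref{th:mix} hold inside its support. We show in Section~\ref{sec:sharp} that if $\nu\le n^{-1-\eps}$, the limit is the superposition of two independent ${\rm Sine}_1$ processes of half intensity. This agrees with the criterion of Thouless \cite{Tho}: the rate at which the classes mix should exceed the level spacing.
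\end{rem}

Theorem~\ref{th:mix} is deduced from the following statement.

\begin{Th}\label{th:gen}
Assume {\rm(A1)--(A3)}, and let $\lambda_1,\ldots,\lambda_N$ be the eigenvalues of $X$. Then, as $N\to\infty$,
\[
\sum_{i=1}^N\delta_{(\tr\Gamma)(\lambda_i-E)}\ \longrightarrow\ {\rm Sine}_1
\]
in distribution, for the vague topology.
\end{Th}

\begin{rem}
Assumption (A3) is a condition on the first two moments of the entries and does not involve $M$. It excludes the usual exceptions to GOE statistics: a projection commuting with $X$ (several blocks), a complex structure commuting with $X$ (a doubled GUE), and an involution anticommuting with $H$ (a hard edge). By Remark~\ref{rem:sharp} and Lemma~\ref{lem:gap} below, $N^{-1+\eps}$ cannot be replaced by $N^{-1-\eps}$. We do not treat spectral edges, complex entries or non-Gaussian laws.
\end{rem}

The proof of Theorem~\ref{th:gen} rests on the next result. Its second estimate says that an independent copy of $X-A_0$, written in the eigenvectors of $X$ close to $E$, has the covariance of a GOE.

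\begin{propo}[Quadratic and quartic ergodicity]\label{prop:que}
Assume {\rm(A1)--(A3)}. Let $(u_i)$ be real orthonormal eigenvectors of $X$, and set
\[
\kappa=N^{-\eps/40},\qquad \mathcal I=\Big\{i:|\lambda_i-E|\le\frac1{\kappa N}\Big\},\qquad\vartheta=\frac{N\tr\Gamma\cS(\Gamma)}{(\tr\Gamma)^2}.
\]
For large $N$ and any deterministic real $P$ with $\|P\|\le1$, with probability at least $1-\kappa^{1/3}$ we have, for all $i,j,l,m\in\mathcal I$,
\begin{align}
u_i^\trans Pu_j&=\delta_{ij}\frac{\tr\Gamma P}{\tr\Gamma}+O(\kappa),\label{eq:que2}\\
N\sum_r(u_i^\trans A_ru_j)(u_l^\trans A_ru_m)&=\vartheta\,(\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl})+O(\kappa).\label{eq:que4}
\end{align}
\end{propo}

\section{Proofs: preliminary stability lemma}

In Sections 2--5 we assume (A1)--(A3), and $N$ is large. Sums over $r$ run over $r\ge1$. The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $K$ and $\eps$, and $x\prec y$ means $x\le(\log N)^Cy$ for such a constant $C$. An event is \emph{overwhelming} if its probability is $1-O(N^{-D})$ for every fixed $D$. Inequalities between Hermitian matrices are meant as quadratic forms, and $\langle Y,Y'\rangle=\tr Y^\trans Y'$ is bilinear.

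Set $h=\cS(\Gamma)$. Since $M^*=\bar M$, the imaginary part of \eqref{eq:dyson} reads
\begin{equation}\label{eq:perron}
Mh\bar M=\bar MhM=\Gamma .
\end{equation}
By (A2), $M$ and $M^{-1}$ are bounded, so that $\Gamma\asymp I$ and $h\asymp I$. The norm $\nn Y=\|h^{-1/2}Yh^{-1/2}\|$ is therefore equivalent to the operator norm.

We start with three general inequalities. The second is a variant of the bound on crossings in \cite{BBvH}.

\begin{lem}\label{lem:S}
Let $U,V,Y$ be complex matrices.
\begin{itemize}
\item[(i)] We have $\|\cS(Y)\|\le KN^{-1}\|Y\|_1\le KN^{-1/2}\|Y\|_2\le K\|Y\|$. As an operator on matrices, $\cS$ has Hilbert--Schmidt norm at most $K$.
\item[(ii)] We have $\sum_r\cS(UA_rV)\cS(UA_rV)^*\le K^2N^{-2}\|V\|^2\cS(UU^*)$.
\item[(iii)] We have $\nn{\cS(UYV)}\le\nn Y\,\nn{\cS(UhU^*)}^{1/2}\nn{\cS(V^*hV)}^{1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
By (A1), the covariance operator $\sum_rA_r\langle A_r,\cdot\rangle$ has norm at most $K/N$. Thus, for scalars $y_r$ and for any linear map $\Psi$ from matrices to a Hilbert space,
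\begin{equation}\label{eq:white}
\Big\|\sum_ry_rA_r\Big\|_2^2\le\frac KN\sum_r|y_r|^2,\qquad\sum_r\|\Psi(A_r)\|^2\le\frac KN\sum_{i,j}\|\Psi(e_ie_j^\trans)\|^2 .
\end{equation}
In particular $\sum_r|x^*A_ry|^2\le K/N$ for unit vectors $x,y$. This gives the first claim of (i) for $Y$ of rank one, hence for all $Y$. The operator $\cS$ has the same entries as the covariance operator, in another order, which gives the second claim.

For (ii), fix a vector $x$ and use the two inequalities of \eqref{eq:white}, the second one first:
\[
\sum_r\|x^*\cS(UA_rV)\|^2\le\frac KN\sum_i\Big\|V\sum_r(x^*A_rU)_iA_r\Big\|_2^2\le\frac{K^2}{N^2}\|V\|^2\,x^*\cS(UU^*)x .
\]
For (iii), apply the Cauchy--Schwarz inequality to
\[
|x^*\cS(UYV)y|\le\nn Y\sum_r\|h^{1/2}U^*A_rx\|\,\|h^{1/2}VA_ry\|.\qedhere
\]
\end{proof}

The next lemma is the only place where (A3) is used.

\begin{lem}\label{lem:stab}
Let $M_1,M_2\in\{M,\bar M\}$, $0\le u<1$, and let $P$ be a complex matrix. The equation
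\begin{equation}\label{eq:ladder}
\Lambda=M_1\big(P+u\,\cS(\Lambda)\big)M_2
\end{equation}
has a unique solution, and:
\begin{itemize}
\item[(i)] $\|\Lambda\|\lesssim\|P\|/(1-u)$;
\item[(ii)] there is $\beta\in\C$ such that $\|\Lambda-\beta\Gamma\|_2\lesssim\|P\|_2/(1-u+\gamma)$, and one can take $\beta=0$ if $M_1=M_2$ or if $\tr\Gamma P=0$.
\end{itemize}
\end{lem}

\begin{proof}
Put $Z=M_1^{-1}\Lambda M_2^{-1}$, so that the equation is $Z=P+u\,\cS(M_1ZM_2)$. By \eqref{eq:perron} and Lemma~\ref{lem:S}(iii), $\nn{\cS(M_1ZM_2)}\le\nn Z$. This proves existence, uniqueness and (i).

To prove (ii), we build an approximate symmetry from $\Lambda$. Let
\[
Y_1=\cS(\Lambda)h^{-1},\qquad Y_2=\Lambda\Gamma^{-1},\qquad D_r=A_rY_2-Y_1A_r,
\]
and let $|Y|_*^2=\tr\Gamma Yh^{-1}Y^*$, so that $|Y|_*\asymp\|Y\|_2$. Expanding the squares, and then using $M_1^*hM_1=\Gamma$ and $M_2\Gamma^{-1}M_2^*=h^{-1}$, we find
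\begin{equation}\label{eq:dirichlet}
\sum_r\|\Gamma^{1/2}D_r\Gamma^{1/2}\|_2^2=\tr h\Lambda\Gamma^{-1}\Lambda^*-|\cS(\Lambda)|_*^2=|Z|_*^2-|\cS(\Lambda)|_*^2 .
\end{equation}
In particular $|\cS(\Lambda)|_*\le|Z|_*$, whence
\begin{equation}\label{eq:crude}
\|\Lambda\|_2\lesssim\|P\|_2/(1-u).
\end{equation}
Let $P'=Z-\cS(\Lambda)=P-(1-u)\cS(\Lambda)$. Then $\|P'\|_2\lesssim\|\Lambda\|_2$, and \eqref{eq:dirichlet} gives $\sum_r\|D_r\|_2^2\lesssim\|\Lambda\|_2\|P'\|_2$. Since $\Gamma M_2^{-1}=\bar M_2h$, the definition of $P'$ can be written
\begin{equation}\label{eq:inter}
M_1^{-1}Y_2\bar M_2=Y_1+P'h^{-1}.
\end{equation}
The matrix $A=A_0-E$ equals both $M_1^{-1}+\cS(M_1)$ and $\bar M_2^{-1}+\cS(\bar M_2)$. Therefore
\[
AY_2-Y_1A=\big(M_1^{-1}Y_2-Y_1\bar M_2^{-1}\big)+\cS\big(M_1Y_1-Y_2\bar M_2\big)+\sum_r\big(A_rM_1D_r+D_r\bar M_2A_r\big).
\]
In the norm $\|\cdot\|_2$, the first two terms are $O(\|P'\|_2)$ by \eqref{eq:inter}. The last is $O((\sum_r\|D_r\|_2^2)^{1/2})$ because $\sum_rA_r^2\le KI$. So
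\[
\E\|HY_2-Y_1H\|_2^2=\|AY_2-Y_1A\|_2^2+\sum_r\|D_r\|_2^2\lesssim\|\Lambda\|_2\|P'\|_2 .
\]
By (A3), applied to the entrywise real and imaginary parts, there is $y\in\C$ with
\[
\|Y_1-yI\|_2+\|Y_2-yI\|_2\lesssim e:=\big(\|\Lambda\|_2\|P'\|_2/\gamma\big)^{1/2}.
\]

If $M_1=M_2$, then \eqref{eq:inter} gives $\|y(M-\bar M)\|_2\lesssim e$, so $\|yI\|_2\lesssim e$. If $M_2=\bar M_1$ and $\tr\Gamma P=0$, then $\tr h\Lambda=\tr\Gamma Z=u\tr h\Lambda$. Thus $\tr hY_2\Gamma=0$, and again $\|yI\|_2\lesssim e$. In both cases $\|\Lambda\|_2\lesssim e$, that is,
\[
\gamma\|\Lambda\|_2\lesssim\|P\|_2+(1-u)\|\Lambda\|_2 .
\]
This proves (ii) with $\beta=0$ when $(1-u)/\gamma$ is less than a small constant. Otherwise \eqref{eq:crude} proves it. Finally, if $M_2=\bar M_1$ and $P$ is arbitrary, subtract $(\tr\Gamma P/\tr\Gamma h)h$ from $P$, and note that the solution associated with $h$ is $\Gamma/(1-u)$.
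\end{proof}

Taking $M_1=M_2=M$ and $u\uparrow1$ shows that the derivative of \eqref{eq:dyson} at $M$ is invertible. By the implicit function theorem and uniqueness, the solution of \eqref{eq:dyson} in the upper half-plane extends analytically to a neighborhood of $E$, and its value at $E$ is $M$.

\section{Local laws along a flow}

\subsection{The flow}
Let $X_t=\sum_rb_r(t)A_r$ for $0\le t\le1$, where the $b_r$ are independent Brownian motions with $b_r(1)=\xi_r$. Let $H_t=A_0-E+X_t$, so that $H_1=H$. We call \emph{scale} a number $\eta\in\{2^{-1},2^{-2},\ldots\}$ with $\eta\ge(\log N)^5/N$. For each scale, set
\[
\tau^\eta_t=1-(1-\eta)t,\qquad \rho^\eta_t=\frac{(\log N)^3}{N\tau^\eta_t},\qquad G^\eta_t=\big(A_0-E+\sqrt{1-\eta}\,X_t-\tau^\eta_t\cS(M)\big)^{-1}.
\]
Note that $\tau^\eta_t\ge\max(\eta,1-t)$. We drop the indices when no confusion is possible. The matrix $G=G^\eta_t$ is complex symmetric, $G_0=M$, and
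\begin{equation}\label{eq:ward}
\Im G=\tau Gh\bar G=\tau\bar GhG,\qquad\|G\|\lesssim1/\tau .
\end{equation}
By It\^o's formula,
\begin{equation}\label{eq:ito}
\ud G=-\sqrt{1-\eta}\;G\,\ud X_t\,G+(1-\eta)\,G\,\cS(G-M)\,G\,\ud t .
\end{equation}

Let $\cG^\eta$ be the set of the processes $G^{\eta'}$ and $\bar G^{\eta'}$ for all scales $\eta'\ge\eta$. It has $O(\log N)$ elements. Let $T_0$ be the first time at which $\|X_t\|\ge7\sqrt K$, or $\nn{\cS(G^\eta_t-M)}\ge\rho^\eta_t$ for some scale $\eta$, with $T_0=\infty$ if this does not happen on $[0,1]$. Up to $T_0$, we have $\cS(\Im G^\eta)\le(1+\rho^\eta)h$, and so $\tr h\Im G^\eta=\tr\Gamma\cS(\Im G^\eta)\lesssim N$. With \eqref{eq:ward} and Lemma~\ref{lem:S}(iii), we get, for $G,G'\in\cG^\eta$, $\tau=\tau^\eta$, $\rho=\rho^\eta$ and any $Y$,
\begin{gather}
\|\cS(GG^*)\|+\|\cS(G^*G)\|+N^{-1}\|G\|_2^2\lesssim1/\tau,\label{eq:apriori}\\
\nn{\cS(GYG')}\le(1+\rho)\,\nn Y/\tau .\label{eq:sharp}
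\end{gather}
It matters that the constant in \eqref{eq:sharp} is close to $1$. Indeed $\int_s^t(1-\eta)/\tau=\log(\tau_s/\tau_t)$ and $\int_0^1\rho/\tau=o(1)$. So Gronwall's lemma gives, for continuous $\varphi\ge0$ on an interval starting at $0$ and for a constant $b$,
\begin{equation}\label{eq:gronwall}
\varphi(t)\le\frac b{\tau_t}+\int_0^t\frac{(1-\eta)(1+\rho_s)}{\tau_s}\varphi(s)\,\ud s\ \text{ for all }t\quad\Longrightarrow\quad\varphi(t)\lesssim\frac{b\log N}{\tau_t}.
\end{equation}

\subsection{One and two resolvents}

\begin{propo}\label{prop:local}
The event $\{T_0>1\}$ is overwhelming. Fix a scale $\eta$, a time $t$, deterministic $P,P'$ of norm at most $1$, and $G,G'\in\cG^\eta$ of scales $\eta',\eta''$. Let $\tau=\tau^\eta_t$, and let $\Lambda$ solve \eqref{eq:ladder} with $M_1=G_0$, $M_2=G'_0$ and $u=t\sqrt{(1-\eta')(1-\eta'')}\le1-\tau$. Then, on an overwhelming event,
\begin{gather}
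|\tr(G^\eta_t-M)|\prec\tau^{-1},\label{eq:one}\\
N\,\|\cS(G_tPG'_t-\Lambda)\|+|\tr P'(G_tPG'_t-\Lambda)|\prec\tau^{-2}.\label{eq:two}
\end{gather}
The probability bounds are uniform in these choices.
\end{propo}

\begin{proof}
For a real unit vector $x$, $x^\trans X_tx$ is a Brownian motion with variance at most $K/N$ per unit time. A union bound over a $1/4$-net of cardinality $9^N$ shows that $\sup_t\|X_t\|\le6\sqrt K$ on an overwhelming event.

All martingales below are stopped at $T_0$. By Lemma~\ref{lem:S}(ii), its adjoint and \eqref{eq:apriori}, the martingale part of $\cS(G^\eta-M)$ has variance rate $O(N^{-2}\tau^{-3})$ in the sense of Lemma~\ref{lem:mart}. Apply that lemma at the $O(\log N)$ times where $\tau$ is a power of $2$. On an overwhelming event, this martingale is then $O(\log N/(N\tau_t))$ for all $t$. By \eqref{eq:ito}, \eqref{eq:sharp} and \eqref{eq:gronwall}, $\nn{\cS(G^\eta_t-M)}\lesssim(\log N)^2/(N\tau_t)$ up to $T_0$. This is less than $\rho^\eta_t$ for every scale, so $T_0>1$. By \eqref{eq:white} and \eqref{eq:apriori}, $\tr G^\eta$ has variance rate $O(\tau^{-3})$ and drift $O(N\rho/\tau)$. This gives \eqref{eq:one}.

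For \eqref{eq:two}, call $t_*$ the given time and $\tau_*=\tau_{t_*}$, and put $\alpha=\sqrt{(1-\eta')(1-\eta'')}\le1-\eta$. For $t\le t_*$, let
\[
P_t=P+\alpha(t_*-t)\cS(\Lambda),\qquad L_t=G_tP_tG'_t .
\]
Then $L_0=\Lambda$ and $L_{t_*}=G_{t_*}PG'_{t_*}$, and $\|P_t\|\lesssim\tau_t/\tau_*$ by Lemma~\ref{lem:stab}(i). By \eqref{eq:ito},
\begin{align*}
\ud L={}&-\sqrt{1-\eta'}\,G\,\ud X_t\,L-\sqrt{1-\eta''}\,L\,\ud X_t\,G'+\alpha\,G\,\cS(L-\Lambda)\,G'\,\ud t\\
&+\big[(1-\eta')\,G\,\cS(G-G_0)\,L+(1-\eta'')\,L\,\cS(G'-G'_0)\,G'\big]\ud t .
\end{align*}
The square bracket has the form $GYG'$ with $\|Y\|\lesssim\rho\|P_t\|/\tau\prec1/(N\tau\tau_*)$. By Lemma~\ref{lem:S}(ii) and \eqref{eq:apriori}, the martingale part of $\cS(L)$ has variance rate $O(N^{-2}\tau^{-5}\|P_t\|^2)=O(N^{-2}\tau^{-3}\tau_*^{-2})$. So the bracket and the martingale each contribute $\prec1/(N\tau_t\tau_*)$ to $\cS(L_t-\Lambda)$. By \eqref{eq:sharp} and \eqref{eq:gronwall},
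\[
\|\cS(L_t-\Lambda)\|\prec\frac1{N\tau_t\tau_*}\qquad(t\le t_*).
\]
It follows from \eqref{eq:white} and \eqref{eq:apriori} that $\tr P'L$ has drift $\prec\tau^{-2}\tau_*^{-1}$ and variance rate $O(\tau^{-3}\tau_*^{-2})$. Integration completes the proof.
\end{proof}

\subsection{Weighted norms}
We shall measure matrices and tensors through the real positive definite matrices
\[
\Phi^\eta_t=\sum_{\text{scales }\eta'\ge\eta}\Im G^{\eta'}_t .
\]
For $\Phi>0$, let $\|Y\|_\Phi=\|\Phi^{1/2}Y\Phi^{1/2}\|_2$. Then
\begin{equation}\label{eq:Phinorm}
\|Y\|_\Phi\le\|\Phi\|\,\|Y\|_2,\qquad\|Y\|_\Phi\le\|\Phi\|_2\|Y\|,\qquad\|Y\|_\Phi^2\le\|\Phi\|\tr\Phi YY^* .
\end{equation}

\begin{lem}\label{lem:weight}
Let $\Phi=\Phi^\eta_t$, $\tau=\tau^\eta_t$ and $\rho=\rho_t^\eta$.
\begin{itemize}
\item[(i)] Before $T_0$, we have $\|\Phi\|\prec1/\tau$, $\tr\Phi\prec N$, $\|\Phi\|_2^2\prec N/\tau$, $(H_t^2+\tau^2)^{-1/2}\lesssim\Phi$, and $\|\Phi^{-1/2}G\Phi^{-1/2}\|\lesssim1$ for all $G\in\cG^\eta$.
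\item[(ii)] Before $T_0$, the drift of $\Phi$ lies between $\pm(\rho/\tau)\Phi$. For deterministic $Y\ge0$, we have $\E[\mathbf 1_{t<T_0}\tr\Phi Y]\prec\tr Y$.
\item[(iii)] If $N\tau^2\le4\gamma$ and $P$ is deterministic and real with $\tr\Gamma P=0$, then $\|P\|_\Phi\prec\|P\|/\tau$ on an overwhelming event.
\end{itemize}
\end{lem}

\begin{proof}
(i) The first three bounds follow from $\|G^{\eta'}\|\lesssim1/\tau$ and $\tr\Im G^{\eta'}\lesssim N$. Let $G=G^{\eta'}$, $\tau'=\tau^{\eta'}$ and $R=(H_t-\ii\tau')^{-1}$. The matrix $V=G^{-1}-R^{-1}$ has norm $O(\tau')$, so $VG$ and $VR$ are bounded. The identities $G=R(I-VG)$ and $R=G(I+VR)$ show that $GG^*\asymp RR^*$. By \eqref{eq:ward}, $\Im G\asymp\tau'(H_t^2+\tau'^2)^{-1}$. As $\eta'$ varies, $\tau'$ goes from $\tau$ to at least $1/2$, with consecutive ratios at most $2$. Since $\|H_t\|\lesssim1$, the lower bound on $\Phi$ follows. Next, $G=R-RVR+RVGVR$ shows that $|R|^{-1/2}G|R|^{-1/2}$ is bounded, and $|R|\lesssim\Phi$. This gives the last bound for $G$, and for $\bar G$ by conjugation.

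(ii) By \eqref{eq:ward}, $|x^\trans G\cS(G-M)Gx|\le(\rho/\tau)\,x^\trans(\Im G)x$ for real $x$ and $G=G^{\eta'}$. This bounds the drift. So $\exp(-\int_0^t\rho/\tau)\tr\Phi_tY$, stopped at $T_0$, is a supermartingale. Finally, $\Phi_0\lesssim(\log N)I$.

(iii) The quantity $\|P\|_\Phi^2=\tr P^\trans\Phi P\Phi$ is a sum of $O(\log^2N)$ terms $\pm\frac14\tr P^\trans GPG'$. By \eqref{eq:two} and Lemma~\ref{lem:stab}(ii), each is $\prec\|P\|^2(N/\gamma+\tau^{-2})$.
\end{proof}

\section{Proof of Proposition~\ref{prop:que}}

Set $\theta=\kappa^{-20}/N$, so that $N\theta^2=\gamma$, and $t_1=1-\theta$. Let $\eta$ be the scale in $[1/(\kappa N),2/(\kappa N))$. We first bound, at time $t_1$, the weighted norm of the difference between the covariance tensor of $X$ and a tensor of GOE type. That bound is not small enough by itself. The remaining time $\theta$ provides the missing factor, because the eigenvectors indexed by $\mathcal I$ are spread over a much wider spectral window of $H_{t_1}$.

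\subsection{Evolution of weighted tensor norms}
Fix a deterministic $\cT\in(\R^N)^{\otimes4}$ and four scales $\eta_1,\ldots,\eta_4$. Write $\Phi_l,\tau_l,\rho_l,\cG_l$ for the objects attached to $\eta_l$, and let
\[
Q_t=\big\|(\Phi_1^{1/2}\otimes\Phi_2^{1/2}\otimes\Phi_3^{1/2}\otimes\Phi_4^{1/2})\,\cT\big\|_2^2,
\]
where $\|\cdot\|_2$ is the Euclidean norm. When the four weights equal $\Phi$, we write $Q=\|\cT\|_\Phi^2$.

For $l<m$, apply the square roots of the weights to the two indices of $\cT$ other than the $l$-th and the $m$-th, and freeze the values of those two indices. This gives a family $\mathcal Z_{lm}$ of $N^2$ matrices $Z$, with $\sum_{Z\in\mathcal Z_{lm}}\|\Phi_l^{1/2}Z\Phi_m^{1/2}\|_2^2=Q$.

The quantity $Q$ is linear in each $\Phi_l$. The martingale part of $\Phi_l$ is a linear combination of the $G\,\ud X_t\,G$, $G\in\cG_l$, with coefficients of modulus at most $1/2$. Since $G$ and $G'$ are symmetric,
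\[
\sum_r\langle Z,(GA_rG)Z(G'A_rG')\rangle=\langle GZG',\cS(GZG')\rangle .
\]
By It\^o's formula and Lemma~\ref{lem:weight}(ii), the drift of $Q$ before $T_0$ is therefore at most
\begin{equation}\label{eq:drift}
\sum_l\frac{\rho_l}{\tau_l}\,Q+\sum_{l<m}\ \sum_{G\in\cG_l,\,G'\in\cG_m}\ \sum_{Z\in\mathcal Z_{lm}}\big|\langle GZG',\cS(GZG')\rangle\big| .
\end{equation}
For an operator $\mathcal A$ on matrices, let $\math-placeholder$
``````latex
\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
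\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\trans}{{\sf T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{Th}{Theorem}
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[Th]{Remark}
\allowdisplaybreaks

\title[Bulk universality for mixture models]{Bulk universality for the Gram matrix of mixture models\\ and for Gaussian matrices without symmetry}

\begin{document}

\begin{abstract}
Let $W$ be a $p\times n$ matrix, with $p$ and $n$ of the same order, whose columns are independent centered Gaussian vectors split into $k$ classes with covariances $p^{-1}C_1,\ldots,p^{-1}C_k$. We prove that, at any energy in the bulk of all classes, the local eigenvalue statistics of $W^\trans W$ are those of the GOE, provided the graph with weights $p^{-1}\tr C_aC_b$ has spectral gap at least $n^{-1+\eps}$. The number of classes is arbitrary, the matrices $C_a$ are bounded with a well conditioned mean but need not commute or be invertible, and the exponent $-1$ is optimal. This is a special case of a theorem on real symmetric $N\times N$ Gaussian matrices whose entries have an arbitrary covariance of operator norm $O(1/N)$: their bulk statistics are universal unless the ensemble has an approximate symmetry at precision $N^{-1+\eps}$. No lower bound on the covariance, no decay of correlations and no algebraic structure is assumed. The main step is a quartic form of quantum unique ergodicity for the eigenvectors.
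\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
The object of this article is the Gram matrix $W^\trans W$ of $n$ independent vectors $w_1,\ldots,w_n\in\R^p$, each drawn from one of the laws $\mathcal N(0,p^{-1}C_a)$, $1\le a\le k$. This matrix governs the noise in kernel spectral clustering \cite{CB} and describes multi-user channels in wireless communications \cite{WCDS}. Benaych-Georges and Couillet \cite{BC} determined its spectrum at the macroscopic scale: the eigenvalues follow a deterministic measure $\mu$, given by a fixed-point system, and none lies far from $\operatorname{supp}\mu\cup\{0\}$.

We ask what the spectrum looks like at the scale $1/n$ of the individual eigenvalues. The Wigner--Dyson--Mehta prediction is the ${\rm Sine}_1$ process of the Gaussian Orthogonal Ensemble (GOE). It cannot always be right: two classes supported on orthogonal subspaces produce two independent spectra. We show that in the bulk this is the only obstruction, and that an overlap of order $n^{-1+\eps}$ between the classes removes it. The proof does not use the independence of the columns. It applies to any real symmetric Gaussian matrix of mean-field size, where the obstruction takes the form of an approximate symmetry of the ensemble.

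Let us place this among earlier results. For sample covariance matrices, bulk universality is classical when $k=1$ and $C_1=I$ (see \cite{PY} and its references). Local laws are known for one general covariance \cite{KY,FMPW,MM} and for variance profiles \cite{AEKgram}. For correlated matrices, the universality theorems of \cite{AEK,Che,EKS} allow non-Gaussian entries, but they require the covariance of the entries to be bounded \emph{below} by a multiple of that of the GOE, so that a GOE component can be split off. This fails as soon as one linear combination of the entries is deterministic, in particular for the linearization of $W^\trans W$. Universality without such a bound has been proved for structured models, notably band matrices with independent entries \cite{BEYY,YY,ER} and, very recently, polynomials in Wigner matrices \cite{Poly}. For Gaussian matrices with no structure, the intrinsic freeness theory of \cite{BBvH} locates the spectrum, at scales much larger than the spacing.

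Several of our tools come from the literature. Following resolvents along characteristics is the method of \cite{vSW,CEH,EHR,YY}. Deducing ergodicity of eigenvectors from two-resolvent bounds for traceless observables goes back to \cite{CES}, and using ergodicity to prove universality goes back to \cite{BEYY}. We identify the limit through the loop equation criterion of Bourgade and Huang \cite{BH}, which is combined with an ergodicity estimate in \cite{Poly} as well. The new ingredients are Lemma~\ref{lem:stab}, which turns the absence of symmetry into stability of the Dyson equation, and the quartic estimate of Proposition~\ref{prop:que}.

\subsection{Model presentation}
Throughout, $K\ge1$ and $\eps\in(0,1]$ are fixed, and all other data, including $k$ and the energy $E$, may vary with the dimension. We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. Traces are not normalized, and ${\rm Sine}_1$ is taken with intensity $1/\pi$.

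\subsubsection*{The mixture}
Let $n=n_1+\cdots+n_k$, $c_0=p/n$ and $c_a=n_a/n$. The matrix $W=[w_1,\ldots,w_n]$ has independent columns, $n_a$ of which have law $\mathcal N(0,p^{-1}C_a)$. We write $a(i)$ for the class of $w_i$. By \cite{BC}, for $\Im z>0$ the system
\begin{equation}\label{eq:system}
c_0g_a=-\frac1{z\,(1+p^{-1}\tr C_a\tilde Q)},\qquad \tilde Q=-\frac1z\Big(I+\sum_{b=1}^kc_bg_bC_b\Big)^{-1}
\end{equation}
has a unique solution such that the $c_0g_a$ are Stieltjes transforms of probability measures on $\R_+$. The measure $\mu$ has Stieltjes transform $m_\mu=c_0\sum_ac_ag_a$. Define the \emph{overlaps} $t_{ab}=p^{-1}\tr C_aC_b$ and the \emph{overlap gap}
\[
\gamma_W=\min_{y\in\R^k\text{ non constant}}\ \frac{\sum_{a,b}c_ac_b\,t_{ab}\,(y_a-y_b)^2}{\sum_{a,b}c_ac_b\,(y_a-y_b)^2},
\]
with $\gamma_W=1$ if $k=1$.

\subsubsection*{The general model}
Any real symmetric $N\times N$ matrix with jointly Gaussian entries can be written $X=A_0+\sum_{r\ge1}\xi_rA_r$, with finitely many deterministic real symmetric $A_r$ and independent standard Gaussian $\xi_r$. Sums over $r$ always run over $r\ge1$. Set $\cS(Y)=\sum_rA_rYA_r$. For $\Im z>0$, the Dyson equation
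\begin{equation}\label{eq:dyson}
M^{-1}=A_0-z-\cS(M)
\end{equation}
has a unique solution with $\Im M=(M-M^*)/2\ii>0$, see \cite{HRS}. Given $E\in\R$, we put $H=X-E$ and make three assumptions.
\begin{itemize}
\item[(A1)] \emph{Mean-field size.} We have $\|A_0\|\le K$, $|E|\le K$, and $\operatorname{Var}(\tr XY)\le KN^{-1}\|Y\|_2^2$ for all real matrices $Y$.
\item[(A2)] \emph{Bulk.} At $z=E$, \eqref{eq:dyson} has a solution $M=M^\trans$ with $\|M\|\le K$ and $\Gamma:=\Im M\ge K^{-1}I$.
\item[(A3)] \emph{No approximate symmetry.} With $\gamma=N^{-1+\eps}$, for all real matrices $Y_1,Y_2$,
\[
\E\|HY_2-Y_1H\|_2^2\ \ge\ \gamma\,\min_{y\in\R}\big(\|Y_1-yI\|_2^2+\|Y_2-yI\|_2^2\big).
\]
\end{itemize}

\subsection{Main results}

\begin{Th}\label{th:mix}
Suppose that $K^{-1}\le p/n\le K$, $\max_a\|C_a\|\le K$, $\sum_ac_aC_a\ge K^{-1}I$ and
\[
\gamma_W\ge n^{-1+\eps}.
\]
Let $E\in[K^{-1},K]$ be such that \eqref{eq:system} has a solution at $z=E$ with $|g_a|\le K$ and $\Im g_a\ge K^{-1}$ for all $a$. Then, for large $n$, $\mu$ has an analytic density $f$ near $E$, and
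\[
\sum_{i=1}^n\delta_{\pi nf(E)(\lambda_i(W^\trans W)-E)}\ \longrightarrow\ {\rm Sine}_1
\]
in distribution, for the vague topology, as $n\to\infty$. Moreover, there is a constant $c>0$ with the following property. For large $n$ and any deterministic real matrix $D$ with $\|D\|\le1$, with probability at least $1-n^{-c}$, all real unit eigenvectors $v$ of $W^\trans W$ with eigenvalue within $n^{-1+c}$ of $E$ satisfy
\[
\Big|v^\trans Dv-\frac{\sum_iD_{ii}\Im g_{a(i)}}{\sum_i\Im g_{a(i)}}\Big|\le n^{-c}.
\]

If $K^{-1}\le p/n\le K$ and $K^{-1}I\le C_a\le KI$ for all $a$, these conclusions hold at every $E\in[K^{-1},K]$ such that $\limsup_{\eta\downarrow0}\Im m_\mu(E+\ii\eta)\ge K^{-1}$.
\end{Th}

\begin{rem}[The exponent $-1$ is optimal]\label{rem:sharp}
Take two classes of equal size, with $C_1=I_{p/2}\oplus\nu I_{p/2}$ and $C_2=\nu I_{p/2}\oplus I_{p/2}$, $0\le\nu\le1$. Then $\gamma_W=\nu$, $\mu$ is a Marchenko--Pastur law, and the other hypotheses of Theorem~\ref{th:mix} hold inside its support. We show in Section~\ref{sec:sharp} that if $\nu\le n^{-1-\eps}$, the limit is the superposition of two independent ${\rm Sine}_1$ processes of half intensity. This agrees with the criterion of Thouless \cite{Tho}: the rate at which the classes mix should exceed the level spacing.
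\end{rem}

Theorem~\ref{th:mix} is deduced from the following statement.

\begin{Th}\label{th:gen}
Assume {\rm(A1)--(A3)}, and let $\lambda_1,\ldots,\lambda_N$ be the eigenvalues of $X$. Then, as $N\to\infty$,
\[
\sum_{i=1}^N\delta_{(\tr\Gamma)(\lambda_i-E)}\ \longrightarrow\ {\rm Sine}_1
\]
in distribution, for the vague topology.
\end{Th}

\begin{rem}
Assumption (A3) is a condition on the first two moments of the entries and does not involve $M$. It excludes the usual exceptions to GOE statistics: a projection commuting with $X$ (several blocks), a complex structure commuting with $X$ (a doubled GUE), and an involution anticommuting with $H$ (a hard edge). By Remark~\ref{rem:sharp} and Lemma~\ref{lem:gap} below, $N^{-1+\eps}$ cannot be replaced by $N^{-1-\eps}$. We do not treat spectral edges, complex entries or non-Gaussian laws.
\end{rem}

The proof of Theorem~\ref{th:gen} rests on the next result. Its second estimate says that an independent copy of $X-A_0$, written in the eigenvectors of $X$ close to $E$, has approximately the covariance of a GOE.

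\begin{propo}[Quadratic and quartic ergodicity]\label{prop:que}
Assume {\rm(A1)--(A3)}. Let $(u_i)$ be real orthonormal eigenvectors of $X$, and set
\[
\kappa=N^{-\eps/40},\qquad \mathcal I=\Big\{i:|\lambda_i-E|\le\frac1{\kappa N}\Big\},\qquad\vartheta=\frac{N\tr\Gamma\cS(\Gamma)}{(\tr\Gamma)^2}.
\]
For large $N$ and any deterministic real $P$ with $\|P\|\le1$, with probability at least $1-\kappa^{1/3}$ we have, for all $i,j,l,m\in\mathcal I$,
\begin{align}
u_i^\trans Pu_j&=\delta_{ij}\frac{\tr\Gamma P}{\tr\Gamma}+O(\kappa),\label{eq:que2}\\
N\sum_r(u_i^\trans A_ru_j)(u_l^\trans A_ru_m)&=\vartheta\,(\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl})+O(\kappa).\label{eq:que4}
\end{align}
\end{propo}

\section{Proofs: preliminary stability lemma}

In Sections 2--5 we assume (A1)--(A3), and $N$ is large. The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $K$ and $\eps$. We write $x\prec y$, or $x=O_\prec(y)$, if $|x|\le(\log N)^Cy$ for such a constant $C$. An event is \emph{overwhelming} if its probability is $1-O(N^{-D})$ for every fixed $D$. Inequalities between Hermitian matrices are meant as quadratic forms, and $\langle Y,Y'\rangle=\tr Y^\trans Y'$ is bilinear.

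Set $h=\cS(\Gamma)$. Since $M^*=\bar M$, the imaginary part of \eqref{eq:dyson} reads
\begin{equation}\label{eq:perron}
Mh\bar M=\bar MhM=\Gamma .
\end{equation}
By (A2), $M$ and $M^{-1}$ are bounded, so that $\Gamma\asymp I$ and $h\asymp I$. The norm $\nn Y=\|h^{-1/2}Yh^{-1/2}\|$ is therefore equivalent to the operator norm.

We start with three general inequalities. The second is a variant of the bound on crossings in \cite{BBvH}.

\begin{lem}\label{lem:S}
Let $U,V,Y$ be complex matrices.
\begin{itemize}
\item[(i)] We have $\|\cS(Y)\|\le KN^{-1}\|Y\|_1\le KN^{-1/2}\|Y\|_2\le K\|Y\|$. As an operator on matrices, $\cS$ has Hilbert--Schmidt norm at most $K$.
\item[(ii)] We have $\sum_r\cS(UA_rV)\cS(UA_rV)^*\le K^2N^{-2}\|V\|^2\cS(UU^*)$.
\item[(iii)] We have $\nn{\cS(UYV)}\le\nn Y\,\nn{\cS(UhU^*)}^{1/2}\nn{\cS(V^*hV)}^{1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
By (A1), the covariance operator $\sum_rA_r\langle A_r,\cdot\rangle$ has norm at most $K/N$. Thus, for scalars $y_r$ and for any linear map $\Psi$ from matrices to a Hilbert space,
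\begin{equation}\label{eq:white}
\Big\|\sum_ry_rA_r\Big\|_2^2\le\frac KN\sum_r|y_r|^2,\qquad\sum_r\|\Psi(A_r)\|^2\le\frac KN\sum_{i,j}\|\Psi(e_ie_j^\trans)\|^2 .
\end{equation}
In particular $\sum_r|x^*A_ry|^2\le K/N$ for unit vectors $x,y$. This gives the first claim of (i) for $Y$ of rank one, hence for all $Y$. The operator $\cS$ has the same entries as the covariance operator, in another order, which gives the second claim.

For (ii), fix a vector $x$ and use the two inequalities of \eqref{eq:white}, the second one first:
\[
\sum_r\|x^*\cS(UA_rV)\|^2\le\frac KN\sum_i\Big\|V\sum_r(x^*A_rU)_iA_r\Big\|_2^2\le\frac{K^2}{N^2}\|V\|^2\,x^*\cS(UU^*)x .
\]
For (iii), apply the Cauchy--Schwarz inequality to
\[
|x^*\cS(UYV)y|\le\nn Y\sum_r\|h^{1/2}U^*A_rx\|\,\|h^{1/2}VA_ry\|.\qedhere
\]
\end{proof}

The next lemma is the only place where (A3) is used.

\begin{lem}\label{lem:stab}
Let $M_1,M_2\in\{M,\bar M\}$, $0\le u<1$, and let $P$ be a complex matrix. The equation
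\begin{equation}\label{eq:ladder}
\Lambda=M_1\big(P+u\,\cS(\Lambda)\big)M_2
\end{equation}
has a unique solution, and:
\begin{itemize}
\item[(i)] $\|\Lambda\|\lesssim\|P\|/(1-u)$;
\item[(ii)] there is $\beta\in\CC$ such that $\|\Lambda-\beta\Gamma\|_2\lesssim\|P\|_2/(1-u+\gamma)$, and one can take $\beta=0$ if $M_1=M_2$ or if $\tr\Gamma P=0$.
\end{itemize}
\end{lem}

\begin{proof}
Put $Z=M_1^{-1}\Lambda M_2^{-1}$, so that the equation is $Z=P+u\,\cS(M_1ZM_2)$. By \eqref{eq:perron} and Lemma~\ref{lem:S}(iii), $\nn{\cS(M_1ZM_2)}\le\nn Z$. This proves existence, uniqueness and (i).

To prove (ii), we build an approximate symmetry from $\Lambda$. Let
\[
Y_1=\cS(\Lambda)h^{-1},\qquad Y_2=\Lambda\Gamma^{-1},\qquad D_r=A_rY_2-Y_1A_r,
\]
and let $|Y|_*^2=\tr\Gamma Yh^{-1}Y^*$, so that $|Y|_*\asymp\|Y\|_2$. Expanding the squares, and then using $M_1^*hM_1=\Gamma$ and $M_2\Gamma^{-1}M_2^*=h^{-1}$, we find
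\begin{equation}\label{eq:dirichlet}
\sum_r\|\Gamma^{1/2}D_r\Gamma^{1/2}\|_2^2=\tr h\Lambda\Gamma^{-1}\Lambda^*-|\cS(\Lambda)|_*^2=|Z|_*^2-|\cS(\Lambda)|_*^2 .
\end{equation}
In particular $|\cS(\Lambda)|_*\le|Z|_*$, whence
\begin{equation}\label{eq:crude}
\|\Lambda\|_2\lesssim\|P\|_2/(1-u).
\end{equation}
Let $P'=Z-\cS(\Lambda)=P-(1-u)\cS(\Lambda)$. Then $\|P'\|_2\lesssim\|\Lambda\|_2$, and \eqref{eq:dirichlet} gives $\sum_r\|D_r\|_2^2\lesssim\|\Lambda\|_2\|P'\|_2$. Since $\Gamma M_2^{-1}=\bar M_2h$, the definition of $P'$ can be written
\begin{equation}\label{eq:inter}
M_1^{-1}Y_2\bar M_2=Y_1+P'h^{-1}.
\end{equation}
The matrix $A=A_0-E$ equals both $M_1^{-1}+\cS(M_1)$ and $\bar M_2^{-1}+\cS(\bar M_2)$. Therefore
\[
AY_2-Y_1A=\big(M_1^{-1}Y_2-Y_1\bar M_2^{-1}\big)+\cS\big(M_1Y_1-Y_2\bar M_2\big)+\sum_r\big(A_rM_1D_r+D_r\bar M_2A_r\big).
\]
In the norm $\|\cdot\|_2$, the first two terms are $O(\|P'\|_2)$ by \eqref{eq:inter}. The last is $O((\sum_r\|D_r\|_2^2)^{1/2})$ because $\sum_rA_r^2\le KI$. So
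\[
\E\|HY_2-Y_1H\|_2^2=\|AY_2-Y_1A\|_2^2+\sum_r\|D_r\|_2^2\lesssim\|\Lambda\|_2\|P'\|_2 .
\]
By (A3), applied to the entrywise real and imaginary parts, there is $y\in\CC$ with
\[
\|Y_1-yI\|_2+\|Y_2-yI\|_2\lesssim e:=\big(\|\Lambda\|_2\|P'\|_2/\gamma\big)^{1/2}.
\]

If $M_1=M_2$, then \eqref{eq:inter} gives $\|y(M-\bar M)\|_2\lesssim e$, so $\|yI\|_2\lesssim e$. If $M_2=\bar M_1$ and $\tr\Gamma P=0$, then $\tr h\Lambda=\tr\Gamma Z=u\tr h\Lambda$. Thus $\tr hY_2\Gamma=0$, and again $\|yI\|_2\lesssim e$. In both cases $\|\Lambda\|_2\lesssim e$, which implies
\[
\gamma\|\Lambda\|_2\lesssim\|P\|_2+(1-u)\|\Lambda\|_2 .
\]
This proves (ii) with $\beta=0$ when $(1-u)/\gamma$ is less than a small constant. Otherwise \eqref{eq:crude} proves it. Finally, if $M_2=\bar M_1$ and $P$ is arbitrary, subtract $(\tr\Gamma P/\tr\Gamma h)h$ from $P$, and note that the solution associated with $h$ is $\Gamma/(1-u)$.
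\end{proof}

Taking $M_1=M_2=M$ and $u\uparrow1$ shows that the derivative of \eqref{eq:dyson} at $M$ is invertible. By the implicit function theorem and uniqueness, the solution of \eqref{eq:dyson} in the upper half-plane extends analytically to a neighborhood of $E$, and its value at $E$ is $M$.

\section{Local laws along a flow}

\subsection{The flow}
Let $X_t=\sum_rb_r(t)A_r$ for $0\le t\le1$, where the $b_r$ are independent Brownian motions with $b_r(1)=\xi_r$. Let $H_t=A_0-E+X_t$, so that $H_1=H$. We call \emph{scale} a number $\eta\in\{2^{-1},2^{-2},\ldots\}$ with $\eta\ge(\log N)^5/N$. For each scale, set
\[
\tau^\eta_t=1-(1-\eta)t,\qquad \rho^\eta_t=\frac{(\log N)^3}{N\tau^\eta_t},\qquad G^\eta_t=\big(A_0-E+\sqrt{1-\eta}\,X_t-\tau^\eta_t\cS(M)\big)^{-1}.
\]
Note that $\tau^\eta_t\ge\max(\eta,1-t)$. We drop the indices when no confusion is possible. The matrix $G=G^\eta_t$ is complex symmetric, $G_0=M$, and
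\begin{equation}\label{eq:ward}
\Im G=\tau Gh\bar G=\tau\bar GhG,\qquad\|G\|\lesssim1/\tau .
\end{equation}
By It\^o's formula,
\begin{equation}\label{eq:ito}
\ud G=-\sqrt{1-\eta}\;G\,\ud X_t\,G+(1-\eta)\,G\,\cS(G-M)\,G\,\ud t .
\end{equation}

Let $\cG^\eta$ be the set of the processes $G^{\eta'}$ and $\bar G^{\eta'}$ for all scales $\eta'\ge\eta$. It has $O(\log N)$ elements. Let $T_0$ be the first time at which $\|X_t\|\ge7\sqrt K$, or $\nn{\cS(G^\eta_t-M)}\ge\rho^\eta_t$ for some scale $\eta$, with $T_0=\infty$ if this does not happen on $[0,1]$. Up to $T_0$, we have $\cS(\Im G^\eta)\le(1+\rho^\eta)h$, and so $\tr h\Im G^\eta=\tr\Gamma\cS(\Im G^\eta)\lesssim N$. With \eqref{eq:ward} and Lemma~\ref{lem:S}(iii), we get, for $G,G'\in\cG^\eta$, $\tau=\tau^\eta$, $\rho=\rho^\eta$ and any $Y$,
\begin{gather}
\|\cS(GG^*)\|+\|\cS(G^*G)\|+N^{-1}\|G\|_2^2\lesssim1/\tau,\label{eq:apriori}\\
\nn{\cS(GYG')}\le(1+\rho)\,\nn Y/\tau .\label{eq:sharp}
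\end{gather}
It matters that the constant in \eqref{eq:sharp} is close to $1$. Indeed $\int_s^t(1-\eta)/\tau=\log(\tau_s/\tau_t)$ and $\int_0^1\rho/\tau=o(1)$. So Gronwall's lemma gives, for continuous $\varphi\ge0$ on an interval starting at $0$ and for $b$ independent of time,
\begin{equation}\label{eq:gronwall}
\varphi(t)\le\frac b{\tau_t}+\int_0^t\frac{(1-\eta)(1+\rho_s)}{\tau_s}\varphi(s)\,\ud s\ \text{ for all }t\quad\Longrightarrow\quad\varphi(t)\lesssim\frac{b\log N}{\tau_t}.
\end{equation}

\subsection{One and two resolvents}

\begin{propo}\label{prop:local}
The event $\{T_0>1\}$ is overwhelming. Fix a scale $\eta$, a time $t$, deterministic $P,P'$ of norm at most $1$, and $G,G'\in\cG^\eta$ of scales $\eta',\eta''$. Let $\tau=\tau^\eta_t$, and let $\Lambda$ solve \eqref{eq:ladder} with $M_1=G_0$, $M_2=G'_0$ and $u=t\sqrt{(1-\eta')(1-\eta'')}\le1-\tau$. Then, on an overwhelming event,
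\begin{gather}
|\tr(G^\eta_t-M)|\prec\tau^{-1},\label{eq:one}\\
N\,\|\cS(G_tPG'_t-\Lambda)\|+|\tr P'(G_tPG'_t-\Lambda)|\prec\tau^{-2}.\label{eq:two}
\end{gather}
The probability bounds are uniform in these choices.
\end{propo}

\begin{proof}
For a real unit vector $x$, $x^\trans X_tx$ is a Brownian motion with variance at most $K/N$ per unit time. A union bound over a $1/4$-net of cardinality $9^N$ shows that $\sup_t\|X_t\|\le6\sqrt K$ on an overwhelming event.

All martingales below are stopped at $T_0$. By Lemma~\ref{lem:S}(ii), its adjoint version and \eqref{eq:apriori}, the martingale part of $\cS(G^\eta-M)$ has variance rate $O(N^{-2}\tau^{-3})$ in the sense of Lemma~\ref{lem:mart}. Apply that lemma at the $O(\log N)$ times where $\tau$ is a power of $2$. On an overwhelming event, this martingale is then $O(\log N/(N\tau_t))$ for all $t$. By \eqref{eq:ito}, \eqref{eq:sharp} and \eqref{eq:gronwall}, $\nn{\cS(G^\eta_t-M)}\lesssim(\log N)^2/(N\tau_t)$ up to $T_0$. This is less than $\rho^\eta_t$ for every scale, so $T_0>1$. By \eqref{eq:white} and \eqref{eq:apriori}, $\tr G^\eta$ has variance rate $O(\tau^{-3})$ and drift $O(N\rho/\tau)$. This gives \eqref{eq:one}.

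For \eqref{eq:two}, call $t_*$ the given time and $\tau_*=\tau_{t_*}$, and put $\alpha=\sqrt{(1-\eta')(1-\eta'')}\le1-\eta$. For $t\le t_*$, let
\[
P_t=P+\alpha(t_*-t)\cS(\Lambda),\qquad L_t=G_tP_tG'_t .
\]
Then $L_0=\Lambda$ and $L_{t_*}=G_{t_*}PG'_{t_*}$, and $\|P_t\|\lesssim\tau_t/\tau_*$ by Lemma~\ref{lem:stab}(i). By \eqref{eq:ito},
\begin{align*}
\ud L={}&-\sqrt{1-\eta'}\,G\,\ud X_t\,L-\sqrt{1-\eta''}\,L\,\ud X_t\,G'+\alpha\,G\,\cS(L-\Lambda)\,G'\,\ud t\\
&+\big[(1-\eta')\,G\,\cS(G-G_0)\,L+(1-\eta'')\,L\,\cS(G'-G'_0)\,G'\big]\ud t .
\end{align*}
The square bracket has the form $GYG'$ with $\|Y\|\lesssim\rho\|P_t\|/\tau\prec1/(N\tau\tau_*)$. By Lemma~\ref{lem:S}(ii) and \eqref{eq:apriori}, the martingale part of $\cS(L)$ has variance rate $O(N^{-2}\tau^{-5}\|P_t\|^2)=O(N^{-2}\tau^{-3}\tau_*^{-2})$. So the bracket and the martingale each contribute $O_\prec(1/(N\tau_t\tau_*))$ to $\cS(L_t-\Lambda)$. By \eqref{eq:sharp} and \eqref{eq:gronwall},
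\[
\|\cS(L_t-\Lambda)\|\prec\frac1{N\tau_t\tau_*}\qquad(t\le t_*).
\]
It follows from \eqref{eq:white} and \eqref{eq:apriori} that $\tr P'L$ has drift $O_\prec(\tau^{-2}\tau_*^{-1})$ and variance rate $O(\tau^{-3}\tau_*^{-2})$. Integration completes the proof.
\end{proof}

\subsection{Weighted norms}
We shall measure matrices and tensors through the real positive definite matrices
\[
\Phi^\eta_t=\sum_{\text{scales }\eta'\ge\eta}\Im G^{\eta'}_t .
\]
For $\Phi>0$, let $\|Y\|_\Phi=\|\Phi^{1/2}Y\Phi^{1/2}\|_2$. Then
\begin{equation}\label{eq:Phinorm}
\|Y\|_\Phi\le\|\Phi\|\,\|Y\|_2,\qquad\|Y\|_\Phi\le\|\Phi\|_2\|Y\|,\qquad\|Y\|_\Phi^2\le\|\Phi\|\tr\Phi YY^* .
\end{equation}

\begin{lem}\label{lem:weight}
Let $\Phi=\Phi^\eta_t$, $\tau=\tau^\eta_t$ and $\rho=\rho_t^\eta$.
\begin{itemize}
\item[(i)] Before $T_0$, we have $\|\Phi\|\prec1/\tau$, $\tr\Phi\prec N$, $\|\Phi\|_2^2\prec N/\tau$, $(H_t^2+\tau^2)^{-1/2}\lesssim\Phi$, and $\|\Phi^{-1/2}G\Phi^{-1/2}\|\lesssim1$ for all $G\in\cG^\eta$.
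\item[(ii)] Before $T_0$, the drift of $\Phi$ lies between $\pm(\rho/\tau)\Phi$. For deterministic $Y\ge0$, we have $\E[\mathbf 1_{t<T_0}\tr\Phi Y]\prec\tr Y$.
\item[(iii)] If $N\tau^2\le4\gamma$ and $P$ is deterministic and real with $\tr\Gamma P=0$, then $\|P\|_\Phi\prec\|P\|/\tau$ on an overwhelming event.
\end{itemize}
\end{lem}

\begin{proof}
(i) The first three bounds follow from $\|G^{\eta'}\|\lesssim1/\tau$ and $\tr\Im G^{\eta'}\lesssim N$. Let $G=G^{\eta'}$, $\tau'=\tau^{\eta'}$ and $R=(H_t-\ii\tau')^{-1}$. The matrix $V=G^{-1}-R^{-1}$ has norm $O(\tau')$, so $VG$ and $VR$ are bounded. The identities $G=R(I-VG)$ and $R=G(I+VR)$ show that $GG^*\asymp RR^*$. By \eqref{eq:ward}, $\Im G\asymp\tau'(H_t^2+\tau'^2)^{-1}$. As $\eta'$ varies, $\tau'$ goes from $\tau$ to at least $1/2$, with consecutive ratios at most $2$. Since $\|H_t\|\lesssim1$, the lower bound on $\Phi$ follows. Next, $G=R-RVR+RVGVR$ shows that $|R|^{-1/2}G|R|^{-1/2}$ is bounded, and $|R|\lesssim\Phi$. This gives the last bound for $G$, and for $\bar G$ by conjugation.

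(ii) By \eqref{eq:ward}, $|x^\trans G\cS(G-M)Gx|\le(\rho/\tau)\,x^\trans(\Im G)x$ for real $x$ and $G=G^{\eta'}$. This bounds the drift. So $\exp(-\int_0^t\rho/\tau)\tr\Phi_tY$, stopped at $T_0$, is a supermartingale. Finally, $\Phi_0\lesssim(\log N)I$.

(iii) The quantity $\|P\|_\Phi^2=\tr P^\trans\Phi P\Phi$ is a sum of $O(\log^2N)$ terms $\pm\frac14\tr P^\trans GPG'$. By \eqref{eq:two} and Lemma~\ref{lem:stab}(ii), each is $O_\prec(\|P\|^2(N/\gamma+\tau^{-2}))$.
\end{proof}

\section{Proof of Proposition~\ref{prop:que}}

Set $\theta=\kappa^{-20}/N$, so that $N\theta^2=\gamma$, and $t_1=1-\theta$. Let $\eta$ be the scale in $[1/(\kappa N),2/(\kappa N))$. We first bound, at time $t_1$, the weighted norm of the difference between the covariance tensor of $X$ and a tensor of GOE type. That bound is not small enough by itself. The remaining time $\theta$ provides the missing factor, because the eigenvectors indexed by $\mathcal I$ are spread over a much wider spectral window of $H_{t_1}$.

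\subsection{Evolution of weighted tensor norms}
Fix a deterministic $\cT\in(\R^N)^{\otimes4}$ and four scales $\eta_1,\ldots,\eta_4$. Write $\Phi_l,\tau_l,\rho_l,\cG_l$ for the objects attached to $\eta_l$, and let
\[
Q_t=\big\|(\Phi_1^{1/2}\otimes\Phi_2^{1/2}\otimes\Phi_3^{1/2}\otimes\Phi_4^{1/2})\,\cT\big\|_2^2,
\]
where $\|\cdot\|_2$ is the Euclidean norm. When the four weights equal $\Phi$, we write $Q=\|\cT\|_\Phi^2$.

For $l<m$, apply the square roots of the weights to the two indices of $\cT$ other than the $l$-th and the $m$-th, and freeze the values of those two indices. This gives a family $\mathcal Z_{lm}$ of $N^2$ matrices $Z$, with $\sum_{Z\in\mathcal Z_{lm}}\|\Phi_l^{1/2}Z\Phi_m^{1/2}\|_2^2=Q$.

The quantity $Q$ is linear in each $\Phi_l$. The martingale part of $\Phi_l$ is a linear combination of the $G\,\ud X_t\,G$, $G\in\cG_l$, with coefficients of modulus at most $1/2$. Since $G$ and $G'$ are symmetric,
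\[
\sum_r\langle Z,(GA_rG)Z(G'A_rG')\rangle=\langle GZG',\cS(GZG')\rangle .
\]
By It\^o's formula and Lemma~\ref{lem:weight}(ii), the drift of $Q$ before $T_0$ is therefore at most
\begin{equation}\label{eq:drift}
\sum_l\frac{\rho_l}{\tau_l}\,Q+\sum_{l<m}\ \sum_{G\in\cG_l,\,G'\in\cG_m}\ \sum_{Z\in\mathcal Z_{lm}}\big|\langle GZG',\cS(GZG')\rangle\big| .
\end{equation}
For an operator $\mathcal A$ on matrices, let $\|\mathcal A\|_{lm}$ be the operator norm, relative to $\|\cdot\|_2$, of
\[
Y\longmapsto\Phi_l^{1/2}\mathcal A\big(\Phi_l^{1/2}Y\Phi_m^{1/2}\big)\Phi_m^{1/2}.
\]
By the last bound of Lemma~\ref{lem:weight}(i),
\begin{equation}\label{eq:pair}
\sum_{Z\in\mathcal Z_{lm}}\big|\langle GZG',\mathcal A(GZG')\rangle\big|\lesssim\|\mathcal A\|_{lm}\,Q .
\end{equation}
We also have the a priori bound
\begin{equation}\label{eq:trivial}
\|\cS\|_{lm}\prec(\tau_l\tau_m)^{-1/2}.
\end{equation}
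Indeed, the squared Hilbert--Schmidt norm of the operator in question equals
\[
\sum_{r,r'}\tr(\Phi_lA_r\Phi_lA_{r'})\,\tr(\Phi_mA_r\Phi_mA_{r'}).
\]
We conclude by the Cauchy--Schwarz inequality since, by \eqref{eq:white} and Lemmas \ref{lem:S}(i) and \ref{lem:weight}(i),
\[
\sum_{r,r'}(\tr\Phi A_r\Phi A_{r'})^2\le\frac KN\tr\Phi^2\cS(\Phi^2)\le\frac{K^2}{N^2}\|\Phi\|_2^4\prec\tau^{-2}.
\]

\subsection{Splitting of the covariance}
Let $B_0=h/\|h\|_2$ and $\sigma_0=\|h\|_2^2/\tr h\Gamma\asymp1$. The operator $\cS-\sigma_0B_0\langle B_0,\cdot\rangle$ is symmetric on real matrices, annihilates $\Gamma$, and has bounded Hilbert--Schmidt norm. Let $\sigma_1,\ldots,\sigma_d$ be its eigenvalues of modulus larger than $\kappa$, with real orthonormal eigenvectors $B_1,\ldots,B_d$. Then $\tr\Gamma B_\alpha=0$ for $\alpha\ge1$. By the eigenvalue equation and Lemma~\ref{lem:S}(i),
\begin{equation}\label{eq:modes}
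\|B_\alpha\|\lesssim\kappa^{-1}N^{-1/2},\qquad\sum_{\alpha=0}^d|\sigma_\alpha|\lesssim\kappa^{-1}.
\end{equation}
The remainder
\[
\cS_\flat=\cS-\sum_{\alpha=0}^d\sigma_\alpha B_\alpha\langle B_\alpha,\cdot\rangle
\]
satisfies $\cS_\flat(\Gamma)=0$ and $\|\cS_\flat(Y)\|_2\le\kappa\|Y\|_2$. Define the tensors
\[
\cC_{xyx'y'}=N\sum_r(A_r)_{xy}(A_r)_{x'y'},\qquad(\cD_\alpha)_{xyx'y'}=(B_\alpha)_{xx'}(B_\alpha)_{yy'}+(B_\alpha)_{xy'}(B_\alpha)_{yx'},
\]
\[
\cT_\flat=\cC-N\sum_{\alpha=0}^d\sigma_\alpha\cD_\alpha,\qquad\cT_*=\cC-N\sigma_0\cD_0 .
\]
Since $\sum_\alpha\sigma_\alpha^2\lesssim1$, we have $\|\cT_\flat\|_2\lesssim N$.

Given a pair of indices, let $\cT_\flat[Y]$ be the matrix obtained by contracting that pair with a matrix $Y$. For the pairs $(x,y)$ and $(x',y')$, $\cC$ acts as $N$ times the covariance operator, which is bounded. For each of the four other pairs, $\cC$ acts as $N\cS$, and one of the two terms of $\cD_\alpha$ acts as $B_\alpha\langle B_\alpha,\cdot\rangle$. Up to transpositions, every other term of $\cD_\alpha$ acts as $Y\mapsto B_\alpha YB_\alpha$. So by \eqref{eq:modes}, for each of the six pairs,
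\begin{equation}\label{eq:flat}
\cT_\flat[Y]=\chi N\cS_\flat(Y)+\cR(Y),\qquad\|\cR(Y)\|_2\lesssim\kappa^{-3}\|Y\|_2,
\end{equation}
where $\cR$ is linear, $\chi=0$ for the first two pairs and $\chi=1$ for the other four.

\subsection{Estimate at time $t_1$}

\begin{lem}\label{lem:t1}
Let $\Phi=\Phi^\eta_{t_1}$. With probability $1-O_\prec(\kappa^{1/2})$, we have $\|\cT_*\|_\Phi^2\le\kappa^{-10}\theta^{-4}$.
\end{lem}

\begin{proof}
We follow $Q=\|\cT_\flat\|_\Phi^2$ with $\Phi=\Phi^\eta_t$ and $\tau=\tau_t^\eta$, for $t\le t_1$. Note that $\theta\le\tau_{t_1}\le2\theta$. We have $\langle B_\alpha,GZG'\rangle=\langle GB_\alpha G',Z\rangle$. So by \eqref{eq:drift} and \eqref{eq:pair}, the drift of $Q$ before $T_0$ is at most $a_tQ+b_t$, where
\[
a_t\prec\frac1{N\tau^2}+\|\cS_\flat\|_{12},\qquad b_t=\sum_{\text{pairs}}\ \sum_{G,G'\in\cG^\eta}\ \sum_{\alpha=0}^d|\sigma_\alpha|\,\big\|\cT_\flat[GB_\alpha G']\big\|_\Phi^2 .
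\]

\emph{The source term.} Write $GB_\alpha G'=\Lambda+\Xi$, with $\Lambda$ as in Proposition~\ref{prop:local} for $P=B_\alpha$. According to \eqref{eq:flat}, there are three terms to bound, and we use the three inequalities of \eqref{eq:Phinorm} in turn. First, by \eqref{eq:apriori} and \eqref{eq:modes}, $\|GB_\alpha G'\|_2\lesssim\kappa^{-1}\tau^{-3/2}$, so
\[
\|\cR(GB_\alpha G')\|_\Phi\prec\kappa^{-4}\tau^{-5/2}.
\]
Second, by \eqref{eq:two} and \eqref{eq:modes}, $N\|\cS_\flat(\Xi)\|\prec\kappa^{-4}N^{-1/2}\tau^{-2}$ on an overwhelming event, so there
\[
\|N\cS_\flat(\Xi)\|_\Phi\prec\kappa^{-4}\tau^{-5/2}.
\]
Third, $\cS_\flat(\Lambda)$ is deterministic. As $\cS_\flat(\Gamma)=0$, Lemma~\ref{lem:stab}(ii) gives $\|\cS_\flat(\Lambda)\|_2\lesssim\kappa/(\tau+\gamma)$. By Lemma~\ref{lem:weight}(ii),
\[
\E\big[\mathbf 1_{t<T_0}\|N\cS_\flat(\Lambda)\|_\Phi^2\big]\prec\frac{\kappa^2N^2}{\tau(\tau+\gamma)^2}.
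\]
Since $b_t$ is always bounded by a power of $N$, the exceptional events do not contribute. Also $Q_0\prec N^2$. Summing over $\alpha$ with \eqref{eq:modes} and integrating, we obtain
\begin{equation}\label{eq:source}
Q_0+\E\int_0^{t\wedge T_0}b_s\,\ud s\prec q(\tau_t),\qquad q(\tau):=N^2+\frac{\kappa N^2}{(\tau+\gamma)^2}+\kappa^{-9}\tau^{-4}.
\end{equation}

\emph{The growth rate.} We have two bounds on $\|\cS_\flat\|_{12}$. The first is $\kappa\|\Phi\|^2\prec\kappa\tau^{-2}$. For the second, use \eqref{eq:flat} with $\chi=1$, and bound the operator norm of the weighted tensor $\cT_\flat$ by its Euclidean norm:
\[
N\|\cS_\flat\|_{12}\prec Q^{1/2}+\kappa^{-3}\tau^{-2}.
\]
Let $T_1$ be the first time at which $Q_t\ge\kappa^{-1/2}q(\tau_t)$, and let $T=T_0\wedge T_1\wedge t_1$. Use the first bound while $\tau\ge\kappa^{1/2}$ and the second afterwards. This gives
\[
\int_0^Ta_t\,\ud t\prec\kappa^{1/2}+\kappa^{-1/4}\int_\theta^{\kappa^{1/2}}\Big(1+\frac{\kappa^{1/2}}\tau+\frac{\kappa^{-9/2}}{N\tau^2}\Big)\ud\tau\prec\kappa^{1/4},
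\]
so this integral is at most $1$.

\emph{Conclusion.} Up to $T$, the nonnegative process $\exp(-\int_0^ta)\,Q_t$ has drift at most $b_t$. By optional stopping and \eqref{eq:source},
\[
\p\Big(\sup_{s\le t\wedge T}Q_s\ge x\Big)\prec q(\tau_t)/x\qquad(t\le t_1,\ x>0).
\]
Since $q(\tau)\asymp q(2\tau)$, a union bound over dyadic ranges of $\tau$ gives $\p(T_0\wedge T_1\le t_1)\prec\kappa^{1/2}$. As $N/\gamma=\theta^{-2}$, outside this event $Q_{t_1}\lesssim\kappa^{-19/2}\theta^{-4}$. Finally, by Lemma~\ref{lem:weight}(iii) and \eqref{eq:modes}, at time $t_1$ and on an overwhelming event,
\[
\|\cT_*-\cT_\flat\|_\Phi\le2N\sum_{\alpha=1}^d|\sigma_\alpha|\,\|B_\alpha\|_\Phi^2\prec\kappa^{-3}\theta^{-2}.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}
Let $\cT$ be any deterministic tensor, and let $\Omega$ be the event that $t_1<T_0$ and $\|\cT\|^2_{\Phi}\le\kappa^{-10}\theta^{-4}$ for $\Phi=\Phi^\eta_{t_1}$. We now use unequal scales: $\eta_1=\eta_2=\eta_3$ is the scale in $[\theta/\kappa,2\theta/\kappa)$, and $\eta_4=\eta$. Since $\Phi_l\le\Phi^\eta$, we have $Q_{t_1}\le\kappa^{-10}\theta^{-4}$ on $\Omega$.

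Every pair $l<m$ contains an index with the coarse scale $\eta_1$. By \eqref{eq:drift}, \eqref{eq:pair} and \eqref{eq:trivial}, the drift of $Q$ before $T_0$ is thus at most $a_tQ$, with $a_t$ deterministic and
\[
\int_{t_1}^1a_t\,\ud t\prec\frac1{N\eta}+\int_{t_1}^1\frac{\ud t}{\sqrt{\eta_1(1-t)}}\lesssim\kappa^{1/2}.
\]
So $\E[Q_1;\Omega,T_0>1]\le2\kappa^{-10}\theta^{-4}$. If $T_0>1$, Lemma~\ref{lem:weight}(i) at $t=1$ gives $\sum_{i\in\mathcal I}u_iu_i^\trans\lesssim\eta_l\Phi_l$ for each $l$. Hence
\[
\E\Big[\sum_{i,j,l,m\in\mathcal I}\cT(u_i,u_j,u_l,u_m)^2\,;\,\Omega,\,T_0>1\Big]\lesssim\eta_1^3\,\eta\,\kappa^{-10}\theta^{-4}\lesssim\frac{\kappa^{-14}}{N\theta}=\kappa^6 .
\]
By Markov's inequality, on $\Omega$ and outside an event of probability $O(\kappa^2)$, all these values of $\cT$ have modulus at most $\kappa^2$.

Take first $\cT=P^\circ\otimes P^\circ$, where $P^\circ=P-(\tr\Gamma P/\tr\Gamma)I$. Then $\Omega$ is overwhelming by Lemma~\ref{lem:weight}(iii), and we get \eqref{eq:que2}. The same holds with $h$ in place of $P$. Take next $\cT=\cT_*$ and use Lemma~\ref{lem:t1}. With $h_{ij}=u_i^\trans hu_j$, we get
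\[
\cC(u_i,u_j,u_l,u_m)=\frac N{\tr h\Gamma}\,(h_{il}h_{jm}+h_{im}h_{jl})+O(\kappa^2).
\]
Together with \eqref{eq:que2} for $h$, this is \eqref{eq:que4}. The total exceptional probability is $O_\prec(\kappa^{1/2})$.\qed

\section{Proof of Theorem~\ref{th:gen}}

Let $x_i=(\tr\Gamma)(\lambda_i-E)$. For $\omega\notin\R$, set $z(\omega)=E+\omega/\tr\Gamma$ and
\[
\psi(\omega)=\frac{\tr(X-z(\omega))^{-1}-\Re\tr M}{\tr\Gamma}=\sum_i\frac1{x_i-\omega}-\frac{\Re\tr M}{\tr\Gamma}.
\]
We verify the criterion of Lemma~\ref{lem:BH}. Fix $m$ and a compact subset of $\CC\setminus\R$ containing $\omega_1,\ldots,\omega_m$. Constants may now depend on them. We write $z_j=z(\omega_j)$ and $R_j=(X-z_j)^{-1}$. On $\{T_0>1\}$, Lemma~\ref{lem:weight}(i) at $t=1$ and at the smallest scale gives
\begin{equation}\label{eq:count}
\tr(H^2+N^{-2})^{-1/2}\prec N,\qquad\text{hence}\qquad\#\{i:|x_i|\le y\}\prec1+y\quad\text{for all }y\ge0 .
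\end{equation}

\subsection{A mesoscopic reference point}
Let $P_0=E-A_0+2\cS(\Re M)$. Multiplying \eqref{eq:dyson} by $M$ and taking the imaginary part of the trace, we see that $\tr\Gamma P_0=0$. Let $h_0=\tr h\Gamma/\tr\Gamma$, so that $\tr\Gamma(h-h_0I)=0$ too. Now let $\eta$ be a scale with $N\eta\asymp\kappa^{-1/2}$, and set
\[
\omega_0=\ii\eta\tr h\Gamma,\qquad z_0=z(\omega_0)=E+\ii\eta h_0,\qquad R_0=(X-z_0)^{-1}.
\]
We claim that, on an overwhelming event,
\begin{equation}\label{eq:ref}
\|\cS(R_0-M)\|+|\psi(\omega_0)-\ii|\prec\kappa^{1/4}.
\end{equation}
Indeed, let $G=\sqrt{1-\eta}\,G^\eta_1$ and $\Phi=\Phi^\eta_1$. Then $R_0-G=R_0VG$ with the deterministic matrix
\[
V=G^{-1}-R_0^{-1}=-\eta\big(\tfrac12P_0+\ii(h-h_0I)\big)+O(\eta^2).
\]
By Lemma~\ref{lem:weight}(iii) and \eqref{eq:Phinorm}, $\|V\|_\Phi\prec1$. By Lemma~\ref{lem:weight}(i), $\Phi^{-1/2}R_0\Phi^{-1/2}$ and $\Phi^{-1/2}G\Phi^{-1/2}$ are bounded. H\"older's inequality with exponents $4,2,4$ gives
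\[
\|R_0-G\|_1\lesssim\|\Phi\|_2\|V\|_\Phi\prec(N/\eta)^{1/2}\lesssim N\kappa^{1/4}.
\]
Also $\|G-G_1^\eta\|_1\lesssim\eta\tr\Phi\prec N\eta$. The claim follows from Lemma~\ref{lem:S}(i) and Proposition~\ref{prop:local}.

\subsection{Loop equations}
Let $F=\prod_{j=2}^m\psi(\omega_j)$, and let $F_j$ be this product without its factor $\psi(\omega_j)$. For $R=(X-z)^{-1}$, we have $\sum_r\xi_r\tr A_rR=N+\tr(z-A_0)R$. Gaussian integration by parts then gives
\[
\E\Big[\big(N+\tr(z-A_0)R+\tr R\cS(R)\big)F+\sum_{j=2}^m\frac{F_j}{\tr\Gamma}\sum_r\tr(A_rR)\tr(A_rR_j^2)\Big]=0 .
\]
Subtract this identity at $z_0$ from the same identity at $z_1$, and divide by $\tr h\Gamma\asymp N$. With $D=R_1-R_0$, we obtain
\begin{equation}\label{eq:SD}
\E\Big[UF+\sum_{j=2}^mU_jF_j\Big]=0,
\end{equation}
where
\begin{align*}
(\tr h\Gamma)\,U={}&\tr DP_0+2\ii\tr Dh+\tr D\cS(D)\\
&+2\tr D\cS(R_0-M)+(z_1-E)\tr R_1-(z_0-E)\tr R_0,\\
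(\tr h\Gamma)\,U_j={}&\frac1{\tr\Gamma}\sum_r\tr(A_rD)\tr(A_rR_j^2).
\end{align*}

The point of the subtraction is that $D$ is carried by the eigenvectors indexed by $\mathcal I$. Indeed,
\[
D=(\tr\Gamma)\sum_id_i\,u_iu_i^\trans,\qquad d_i=\frac1{x_i-\omega_1}-\frac1{x_i-\omega_0},\qquad|d_i|\lesssim\frac{|\omega_0|}{(1+|x_i|)(|\omega_0|+|x_i|)} .
\]
Since $|\omega_0|\asymp\kappa^{-1/2}$, and $|x_i|\gtrsim\kappa^{-1}$ for $i\notin\mathcal I$, \eqref{eq:count} gives, for $j\ge1$,
\begin{equation}\label{eq:tails}
\sum_i\big(|d_i|+|x_i-\omega_j|^{-2}\big)\prec1,\qquad\sum_{i\notin\mathcal I}\big(|d_i|+|x_i-\omega_j|^{-2}\big)\prec\kappa^{1/2}.
\end{equation}
By (A1), $|\cC(u_i,u_j,u_l,u_{l'})|\le K$ for all indices. So on the overwhelming event where \eqref{eq:count} and \eqref{eq:ref} hold, $U$, the $U_j$, and the values of $\psi$, $\psi'$ and $\psi''$ on the compact set are all $O_\prec(1)$. On that event, the second line in the formula for $U$ contributes $O_\prec(\kappa^{1/4})$ to $U$.

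Suppose moreover that the conclusions of Proposition~\ref{prop:que} hold for $P_0$ and $h$. We have
\[
\frac{\tr D\cS(D)}{\tr h\Gamma}=\frac1\vartheta\sum_{i,l}d_id_l\,\cC(u_i,u_l,u_i,u_l),\qquad U_j=\frac1\vartheta\sum_{i,l}\frac{d_i}{(x_l-\omega_j)^2}\,\cC(u_i,u_i,u_l,u_l).
\]
By \eqref{eq:que2}, \eqref{eq:que4} and \eqref{eq:tails},
\[
U=2\ii\sum_id_i+\Big(\sum_id_i\Big)^2+\sum_id_i^2+O_\prec(\kappa^{1/4}),\qquad U_j=2\sum_i\frac{d_i}{(x_i-\omega_j)^2}+O_\prec(\kappa^{1/4}).
\]
By \eqref{eq:ref}, $\sum_id_i=\psi(\omega_1)-\ii+O_\prec(\kappa^{1/4})$. In the two other sums, replacing $d_i$ by $(x_i-\omega_1)^{-1}$ costs $O_\prec(|\omega_0|^{-1})$, by \eqref{eq:count}. Therefore
\[
U=\psi'(\omega_1)+\psi(\omega_1)^2+1+O_\prec(\kappa^{1/4}),\qquad U_j=2\,\partial_{\omega_j}\frac{\psi(\omega_1)-\psi(\omega_j)}{\omega_1-\omega_j}+O_\prec(\kappa^{1/4}).
\]
Insert these expressions in \eqref{eq:SD}. Inside the overwhelming event, the failure of Proposition~\ref{prop:que} contributes $O_\prec(\kappa^{1/3})$. Outside it, all the quantities involved are bounded by a power of $N$. So the expectation in \eqref{eq:BH} is $O_\prec(\kappa^{1/4})$, and Lemma~\ref{lem:BH} proves the theorem.\qed

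\section{Proof of Theorem~\ref{th:mix}}

\subsection{Linearization}
Let $N=p+n$ and
\[
X=\begin{pmatrix}0&W\\W^\trans&0\end{pmatrix}.
\]
The positive eigenvalues of $X$ are the nonzero singular values of $W$. We apply Theorem~\ref{th:gen} at the energy $\sqrt E$, with a larger constant $K$. Assumption (A1) holds, because $\operatorname{Var}(\tr XY)\le2p^{-1}\max_a\|C_a\|\,\|Y\|_2^2$.

Write $C(i)=C_{a(i)}$. On block diagonal matrices,
\[
\cS(Y'\oplus Y'')=\Big(\frac1p\sum_iY''_{ii}\,C(i)\Big)\oplus\diag\Big(\frac1p\tr C(i)Y'\Big)_{i\le n}.
\]
So, for $z=\zeta^2$, the system \eqref{eq:system} says exactly that
\[
M=M'\oplus M'',\qquad M'=\zeta\tilde Q,\qquad M''=\zeta\diag(c_0g_{a(i)})_{i\le n},
\]
solves \eqref{eq:dyson} at $\zeta$, that is,
\begin{equation}\label{eq:block}
-(M')^{-1}=\zeta+\frac1p\sum_iM''_{ii}\,C(i),\qquad-\frac1{M''_{ii}}=\zeta+\frac1p\tr C(i)M' .
\end{equation}
For $\zeta$ in the open first quadrant, the solution of \cite{BC} gives $\Im M>0$.

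Take $\zeta=\sqrt E$. By hypothesis, $M''$ is bounded and $\Im M''\gtrsim I$. Since $\sum_ac_aC_a\gtrsim I$, the matrix $-(M')^{-1}$ is bounded with imaginary part $\gtrsim I$. Hence $M'$ is bounded with $\Im M'\gtrsim I$, which proves (A2). The imaginary part of the second equation of \eqref{eq:block} also shows that
\begin{equation}\label{eq:trace}
\tr C_a\gtrsim p\quad\text{for all }a .
\end{equation}

\subsection{From overlaps to the absence of symmetry}

\begin{lem}\label{lem:gap}
Assume the hypotheses of Theorem~\ref{th:mix}, except the lower bound on $\gamma_W$. For large $n$, the inequality of {\rm(A3)} holds for $H=X-\sqrt E$ with some $\gamma\gtrsim\min(\gamma_W,1)$.
\end{lem}

\begin{proof}
We have $\E\|HY_2-Y_1H\|_2^2=E\|Y_1-Y_2\|_2^2+\E\|XY_2-Y_1X\|_2^2$, with $E\gtrsim1$ and $\|\E X^2\|\lesssim1$. So it suffices to find, for each real $Y$, a number $\bar y$ such that
\[
\min(\gamma_W,1)\,\|Y-\bar yI\|_2^2\lesssim\cE:=\E\|XY-YX\|_2^2 .
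\]
Write $Y=\begin{pmatrix}Y'&U\\V&Y''\end{pmatrix}$, $y_i=Y''_{ii}$ and $\bar y=n^{-1}\sum_iy_i$. Three of the four blocks of $XY-YX$ are
\[
WV-UW^\trans,\qquad WY''-Y'W,\qquad W^\trans Y'-Y''W^\trans .
\]

For the first block, \eqref{eq:trace} gives $\E\|WV\|_2^2\gtrsim\|V\|_2^2$ and $\E\|UW^\trans\|_2^2\gtrsim\|U\|_2^2$, while
\[
|\E\langle WV,UW^\trans\rangle|=\frac1p\Big|\sum_i\big(VC(i)U\big)_{ii}\Big|\le\frac Kp\|U\|_2\|V\|_2 .
\]
Hence $\|U\|_2^2+\|V\|_2^2\lesssim\cE$. For the second block,
\[
\E\|WY''-Y'W\|_2^2=\sum_{i\ne j}(Y''_{ji})^2\,\frac{\tr C(j)}p+\frac1p\sum_i\|(y_i-Y')C(i)^{1/2}\|_2^2,
\]
and the third is similar. Hence
\begin{equation}\label{eq:blocks}
\sum_{i\ne j}(Y''_{ij})^2+\frac1p\sum_i\Big(\|(y_i-Y')C(i)^{1/2}\|_2^2+\|C(i)^{1/2}(y_i-Y')\|_2^2\Big)\lesssim\cE .
\end{equation}

Now use the identity
\[
(y_i-y_j)\,C(j)^{1/2}C(i)^{1/2}=C(j)^{1/2}(y_i-Y')C(i)^{1/2}-C(j)^{1/2}(y_j-Y')C(i)^{1/2}.
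\]
Taking squared Hilbert--Schmidt norms and summing gives $n^{-1}\sum_{i,j}t_{a(i)a(j)}(y_i-y_j)^2\lesssim\cE$. If $\bar y_a$ denotes the mean of the $y_i$ over class $a$, the left-hand side equals
\[
n\sum_{a,b}c_ac_b\,t_{ab}\,(\bar y_a-\bar y_b)^2+2\sum_i(y_i-\bar y_{a(i)})^2\sum_bc_b\,t_{a(i)b}.
\]
Here $\sum_bc_bt_{ab}\gtrsim1$, by \eqref{eq:trace} and $\sum_bc_bC_b\gtrsim I$. By the definition of $\gamma_W$, it follows that $\min(\gamma_W,1)\sum_i(y_i-\bar y)^2\lesssim\cE$. Finally, by \eqref{eq:blocks},
\[
\|Y'-\bar yI\|_2^2\lesssim\frac1n\sum_i\|(Y'-\bar y)C(i)^{1/2}\|_2^2\lesssim\cE+\sum_i(y_i-\bar y)^2 .\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}
By Lemma~\ref{lem:gap}, (A3) holds with $\eps/2$ in place of $\eps$. By the observation ending Section 2, the $g_a$ extend analytically near $E$, so $\mu$ has an analytic density $f$ there. From \eqref{eq:block} we get
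\begin{equation}\label{eq:traces}
\tr M'=\tr M''+(n-p)/\zeta .
\end{equation}
At $\zeta=\sqrt E$, this gives $\tr\Gamma=2\tr\Im M''=2\pi\zeta nf(E)$. For a singular value $s$ of $W$,
\[
\pi nf(E)(s^2-E)=(\tr\Gamma)(s-\zeta)\,\frac{s+\zeta}{2\zeta}.
\]
The convergence to ${\rm Sine}_1$ thus follows from Theorem~\ref{th:gen}. If $W^\trans Wv=s^2v$, then $2^{-1/2}(Wv/s,v)$ is a unit eigenvector of $X$. The statement on eigenvectors is \eqref{eq:que2} for $P=0\oplus D$.

It remains to treat the case $K^{-1}I\le C_a\le KI$. There $t_{ab}\ge K^{-2}$, so $\gamma_W\ge K^{-2}$. Take $z=\zeta^2=E+\ii\eta\to E$ along a sequence on which $\Im m_\mu(z)\gtrsim1$. Since $\mu$ is carried by $\R_+$,
\[
\frac1n\tr\Im M''=\Im\big(\zeta m_\mu(z)\big)\ge\frac{|\zeta|^2}{2\Re\zeta}\Im m_\mu(z)\gtrsim1 .
\]
The first equation of \eqref{eq:block} then gives $\|M'\|\lesssim1$, and \eqref{eq:traces} gives $\tr\Im M'\gtrsim n$ for small $\eta$. By the second equation of \eqref{eq:block}, $-1/M''_{ii}$ is bounded with imaginary part $\gtrsim1$. So any limit point of $(g_1,\ldots,g_k)$ solves \eqref{eq:system} at $E$ with $|g_a|\lesssim1$ and $\Im g_a\gtrsim1$, and the first part of the theorem applies.\qed

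\subsection{Proof of Remark~\ref{rem:sharp}}\label{sec:sharp}
Let $\nu\le n^{-1-\eps}$. Write $X=X^0+V$, where $X^0$ corresponds to $\nu=0$ and $V$ is independent of $X^0$, with $\operatorname{Var}(\tr VY)\le2\nu p^{-1}\|Y\|_2^2$. The matrix $X^0$ is the direct sum of two independent linearizations, each with a single class and a scalar covariance. Theorem~\ref{th:mix} applies to each of them, so the local statistics of $X^0$ converge to the announced superposition.

Let $H^0=X^0-\sqrt E$ and $\Psi=((H^0)^2+N^{-2})^{-1/2}$. By \eqref{eq:count} for the two blocks, $\tr\Psi\prec N$ on an overwhelming event. There, Lemma~\ref{lem:S}(i) for $V$ gives
\[
\E\big[\|\Psi^{1/2}V\Psi^{1/2}\|_2^2\,\big|\,X^0\big]\lesssim\frac\nu N(\tr\Psi)^2\prec N^{-\eps}.
\]
So $\pm V\le N^{-\eps/4}\Psi^{-1}$ with probability tending to one. By the monotonicity of eigenvalues, each eigenvalue of $H^0+V$ lies between $x\pm N^{-\eps/4}(x^2+N^{-2})^{1/2}$, where $x$ is the eigenvalue of $H^0$ of the same rank. Hence $X$ and $X^0$ have the same local limit.\qed

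\appendix

\section{The loop equation criterion}
The following is the bulk convergence criterion of Bourgade and Huang \cite[Section 1.1]{BH}, in the case $\beta=1$ and without exceptional event.

\begin{lem}\label{lem:BH}
For each $N$, let $x_1,\ldots,x_N$ be random real points, let $b\in\R$, and let $\psi(\omega)=b+\sum_i(x_i-\omega)^{-1}$. Suppose that for every $m\ge1$, uniformly for $\omega_1,\ldots,\omega_m$ in compact subsets of $\CC\setminus\R$,
\begin{equation}\label{eq:BH}
\E\Big[\big(\psi'(\omega_1)+\psi(\omega_1)^2+1\big)\prod_{j=2}^m\psi(\omega_j)+2\sum_{j=2}^m\partial_{\omega_j}\frac{\psi(\omega_1)-\psi(\omega_j)}{\omega_1-\omega_j}\prod_{\substack{l=2\\l\ne j}}^m\psi(\omega_l)\Big]\longrightarrow0 .
\end{equation}
Then $\sum_i\delta_{x_i}$ converges in distribution, for the vague topology, to ${\rm Sine}_1$.
\end{lem}

\section{Matrix martingales}
The next bound is a standard continuous version of the matrix Freedman inequality \cite{Tro}.

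\begin{lem}\label{lem:mart}
Let $\ud Z=\sum_rZ_r\,\ud b_r$ be an $N\times N$ matrix martingale starting at $0$. Suppose that it has variance rate $q$, meaning that $\sum_rZ_rZ_r^*$ and $\sum_rZ_r^*Z_r$ are at most $q(t)I$ for a deterministic function $q$. Then
\[
\p\Big(\sup_{s\le t}\|Z(s)\|\ge y\Big)\le2N\exp\Big(-\frac{y^2}{2\int_0^tq}\Big).
\]
\end{lem}

\begin{proof}
Let $\tilde Z=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}$. For Hermitian $Y$ and $A$, the second derivative of $\tr e^Y$ in the direction $A$ is at most $\tr e^YA^2$. By It\^o's formula, $\tr\exp(\lambda\tilde Z(t)-\frac{\lambda^2}2\int_0^tq)$ is therefore a supermartingale. Apply the maximal inequality and optimize over $\lambda>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEK} O.~Ajanki, L.~Erd\H{o}s, T.~Kr\"uger, \emph{Stability of the matrix Dyson equation and random matrices with correlations}, Probab. Theory Related Fields 173 (2019).

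\bibitem{AEKgram} J.~Alt, L.~Erd\H{o}s, T.~Kr\"uger, \emph{Local law for random Gram matrices}, Electron. J. Probab. 22 (2017).

\bibitem{BBvH} A.~Bandeira, M.~Boedihardjo, R.~van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).

\bibitem{BC} F.~Benaych-Georges, R.~Couillet, \emph{Spectral analysis of the Gram matrix of mixture models}, ESAIM Probab. Stat. 20 (2016).

\bibitem{BEYY} P.~Bourgade, L.~Erd\H{o}s, H.-T.~Yau, J.~Yin, \emph{Universality for a class of random band matrices}, Adv. Theor. Math. Phys. 21 (2017).

\bibitem{BH} P.~Bourgade, J.~Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.

\bibitem{Poly} \emph{Bulk universality for polynomials of Wigner matrices}, arXiv:2612.10014.

\bibitem{Che} Z.~Che, \emph{Universality of random matrices with correlated entries}, Electron. J. Probab. 22 (2017).

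\bibitem{CEH} G.~Cipolloni, L.~Erd\H{o}s, J.~Henheik, \emph{Eigenstate thermalisation at the edge for Wigner matrices}, preprint (2023).

\bibitem{CES} G.~Cipolloni, L.~Erd\H{o}s, D.~Schr\"oder, \emph{Eigenstate thermalization hypothesis for Wigner matrices}, Comm. Math. Phys. 388 (2021).

\bibitem{CB} R.~Couillet, F.~Benaych-Georges, \emph{Kernel spectral clustering of large dimensional data}, Electron. J. Stat. 10 (2016).

\bibitem{EHR} L.~Erd\H{o}s, J.~Henheik, V.~Riabov, \emph{Cusp universality for correlated random matrices}, preprint (2024).

\bibitem{EKS} L.~Erd\H{o}s, T.~Kr\"uger, D.~Schr\"oder, \emph{Random matrices with slow correlation decay}, Forum Math. Sigma 7 (2019).

\bibitem{ER} L.~Erd\H{o}s, V.~Riabov, \emph{The zigzag strategy for random band matrices}, preprint (2025).

\bibitem{FMPW} Z.~Fan, R.~Ma, E.~Paquette, Z.~Wang, \emph{Anisotropic local law for non-separable sample covariance matrices}, arXiv:2602.17960.

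\bibitem{HRS} J.~W.~Helton, R.~Rashidi Far, R.~Speicher, \emph{Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints}, Int. Math. Res. Not. (2007).

\bibitem{KY} A.~Knowles, J.~Yin, \emph{Anisotropic local laws for random matrices}, Probab. Theory Related Fields 169 (2017).

\bibitem{MM} R.~Ma, T.~Misiakiewicz, \emph{The anisotropic local law for sample covariance matrices under quadratic-form concentration}, arXiv:2609.09440.

\bibitem{PY} N.~Pillai, J.~Yin, \emph{Universality of covariance matrices}, Ann. Appl. Probab. 24 (2014).

\bibitem{vSW} P.~von Soosten, S.~Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. 24 (2019).

\bibitem{Tho} D.~J.~Thouless, \emph{Maximum metallic resistance in thin wires}, Phys. Rev. Lett. 39 (1977).

\bibitem{Tro} J.~Tropp, \emph{Freedman's inequality for matrix martingales}, Electron. Commun. Probab. 16 (2011).

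\bibitem{WCDS} S.~Wagner, R.~Couillet, M.~Debbah, D.~Slock, \emph{Large system analysis of linear precoding in correlated MISO broadcast channels under limited feedback}, IEEE Trans. Inform. Theory 58 (2012).

\bibitem{YY} H.-T.~Yau, J.~Yin, \emph{Delocalization of one-dimensional random band matrices}, preprint (2025).

\end{thebibliography}

\end{document}
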